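# Hardness of Max-3-Cut on 3-colourable graphs, and the threshold of Max-k-Cut up to o(1/k²)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that it is NP-hard to distinguish 3-colourable graphs from graphs in which every 3-colouring cuts at most a 0.87 fraction of the edges. The previous bound was 16/17 ≈ 0.941, and 0.836 is achievable in polynomial time. We also improve the bounds on $k$-colourable graphs for $k\ge4$. For large $k$ we show that the Frieze–Jerrum algorithm is optimal up to an additive $O(1/(k^2\log k))$, even on $k$-colourable graphs. The reductions start from 2-to-1 games with perfect completeness.

## 1. Introduction

Say that Max-$k$-Cut is *$(c,s)$-hard* if it is NP-hard to distinguish weighted graphs in which some $k$-colouring cuts at least a fraction $c$ of the weight from those in which every $k$-colouring cuts at most a fraction $s$. The case $c=1$ concerns $k$-colourable graphs. Let $\alpha_k$ be the approximation ratio of the Frieze–Jerrum algorithm [FJ, dKPW]; for example, $\alpha_3\approx0.836$.

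### Previous results

Ni [Ni] proved that Max-3-Cut is $(29/30-\varepsilon,\,9/10+\varepsilon)$-hard, which gives the ratio $27/29$. That paper also treats $k\ge4$, and asks about perfect completeness for $k=3$.

**General graphs.** Heilman [H] proved that $\alpha_3$ is optimal under the Unique Games Conjecture, and OpenAI has announced a proof of that conjecture [O1]. Together these give $(1-\varepsilon,\alpha_3+\varepsilon)$-hardness, which settles the ratio of Max-3-Cut on general graphs.

For $k\ge4$ the threshold is then a semidefinite integrality gap [R], whose value is not known. Khot, Kindler, Mossel and O'Donnell [KKMO] bound it by
$$1-\frac1k+\frac{2\ln k}{k^2}+O\Big(\frac{\ln\ln k}{k^2}\Big).$$
These reductions from Unique Games do not produce $k$-colourable graphs.

**$k$-colourable graphs.** For $k=3$ the best result is the $(1,16/17+\varepsilon)$-hardness of Austrin, O'Donnell, Tan and Wright [AOTW]. For small $k\ge4$ the best stated bounds are those of [Ni].

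For large $k$, Guruswami and Sinop [GS] proved $(1,\,1-1/k+C\ln k/k^2)$-hardness, with an unspecified constant $C$, under the 2-to-1 conjecture. That conjecture is proved in [O2], which records this consequence.

### New results

**Theorem 1.** *Max-3-Cut is $(1,\,0.87)$-hard.*

This improves both the completeness and the soundness of the main theorem of [Ni]. It closes about two thirds of the gap between $16/17$ and $\alpha_3$.

Let $\varphi$ and $\Phi$ be the standard normal density and distribution function. Throughout, put
$$r=\frac1{k-1},\qquad q=r-4r^3,\qquad t=\Phi^{-1}(1-1/k).$$

**Theorem 2.** *For every $k\ge4$ and $\varepsilon>0$, Max-$k$-Cut is $(1,s_k+\varepsilon)$-hard, where*
$$s_k=1-\frac1k+2r^3+qk\,\varphi(t)^2\Big(1+\frac{qt^2}{4-8qt^2}\Big).$$

| $k$ | [Ni], general graphs | previous, $k$-colourable | **this paper, $k$-colourable** | algorithm $\alpha_k$ |
|---|---|---|---|---|
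| 3 | 0.931 | 0.941 | **0.870** | 0.836 |
| 4 | 0.957 | 0.965 | **0.901** | 0.857 |
| 5 | 0.971 | 0.975 | **0.909** | 0.876 |
| 6 | 0.978 | 0.981 | **0.916** | 0.891 |
| 7 | 0.983 | 0.985 | **0.923** | 0.903 |

Let $Z^*$ be the maximum of $k$ independent standard normals, and put
$$M_k=\mathbb E Z^*,\qquad \beta_k=1-\frac1k+\frac{M_k^2}{(k-1)^2}.$$
Classically, $M_k^2=2\ln k-\ln\ln k+O(1)$ and $\operatorname{Var}Z^*=O(1/\ln k)$.

**Theorem 3.** *There is an absolute constant $C$ such that, for all sufficiently large $k$, Max-$k$-Cut is $\big(1,\ \beta_k+C/(k^2\ln k)\big)$-hard, while $\alpha_k\ge\beta_k-C\ln^2k/k^3$.*

So, unless P = NP, the approximation threshold is $\beta_k+o(k^{-2})$, both on $k$-colourable graphs and on general graphs. This gives the optimal constant 2 in the bound of [GS]. It also sharpens the bound of [KKMO] on general graphs.

We do not reach $\alpha_3$ on 3-colourable graphs; that remains open. All three theorems use the 2-to-1 theorem of the preprint [O2]. None uses Unique Games.

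### Method

We use long-code tests in the style of [DMR, GS]. A 2-to-1 constraint merges labels in pairs. A cheating colouring can exploit this by giving merged labels equal Fourier coefficients, which add up coherently.

We prevent this by applying a small, correlated noise to each long code. The noise drowns the directions in which coefficients add up coherently on average (Lemmas 4 and 5). Noise normally destroys perfect completeness. We show that the noisy test can be moved back onto the legal edges, changing the value of every colouring by an arbitrarily small amount (Lemma 3).

## 2. Preliminaries

### Notation

Let $\Delta_k\subset\mathbb R^k$ be the probability simplex, with vertices $e_1,\dots,e_k$. Fix a real orthonormal basis $\chi_1,\dots,\chi_{k-1}$ of the mean-zero functions on $[k]$ under the uniform measure. Then $\sum_s\chi_s(c)^2=k-1$ for each $c$.

Every scalar- or vector-valued $f$ on $[k]^L$ is a unique polynomial in the variables $\xi_{a,s}=\chi_s(x_a)$ in which each monomial uses each coordinate $a$ at most once. Let $f_S$ be the sum of the terms whose coordinate set is $S$. Put
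$$f^{=d}=\sum_{|S|=d}f_S,\qquad W_d(f)=\|f^{=d}\|^2,\qquad \operatorname{Inf}_a(f)=\sum_{S\ni a}\|f_S\|^2 .$$
Here $\|\cdot\|$ is the $L^2$ norm, and $|\cdot|$ will denote the Euclidean norm.

Let $\nabla f=(\partial_{a,s}f)_{a,s}$ be the gradient of the polynomial, so that $\|\nabla f\|^2=\sum_a\operatorname{Inf}_a(f)$. An $L\times L$ matrix acts on such arrays through the index $a$. For functions on Gaussian space, $W_d$ denotes the Hermite weight of degree $d$.

### Cited results

A *2-to-1 game* is a distribution on edges $e=(u,v)$ of a bipartite multigraph, with maps $\pi_e:L\to R$ whose fibres all have size two. Its value is the maximum of $\Pr_e[\pi_e(\ell(u))=\ell(v)]$ over labellings $\ell$.

**(A) 2-to-1 theorem** [O2, Theorem 1.1]. For every $\delta>0$ there are fixed alphabets for which it is NP-hard to distinguish 2-to-1 games of value 1 from those of value at most $\delta$.

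**(B) Invariance** [MOO, Theorem 3.20]. For every $k$ and $\eta,\eta'\in(0,1)$ there is $\tau>0$ with the following property. Let $h:[k]^L\to[0,1]$ have all influences at most $\tau$, and let $Q$ be the polynomial of $\sum_d(1-\eta)^dh^{=d}$. Then $\mathbb E\operatorname{dist}(Q(G),[0,1])^2\le\eta'$ for a standard Gaussian array $G$.

**(C) Borell's inequality** [B]. If $s:\mathbb R^n\to[-1,1]$ has Gaussian mean zero and $0\le\rho\le1$, then $\sum_d\rho^dW_d(s)\le\frac2\pi\arcsin\rho$.

**(D) Gaussian maxima** [M, Theorem 2.1]. Let $X\in\mathbb R^k$ be a centred Gaussian vector with unit variances and covariance $\succeq\mathbf 1\mathbf 1^{\mathsf T}/k$. Then $\max_cX_c$ is stochastically dominated by $Z^*$. This is needed only for Theorem 3.

### Functions with small influences

Put $\kappa=t\varphi(t)+1/k$ and $\Theta=\frac k{k-1}\mathbb E(Z^*)^2$.

**Lemma 1.** *For every $k\ge3$ and $\varepsilon>0$ there is $\tau>0$ such that the following holds. Let $h:[k]^L\to\Delta_k$ have all influences at most $\tau$, and let $\mu_c=\mathbb Eh_c$.*

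*(a) If $k=3$ and $\rho=\sqrt{0.3}$, then $\sum_{d\text{ odd}}\rho^dW_d(h)\le\frac9{8\pi}\arcsin\rho+\varepsilon$.*

*(b) If $k\ge4$, then $\sum_{d\ge3\text{ odd}}2^{d-1}r^dW_d(h)\le4r^3\big(\frac12-W_1(h)\big)+\varepsilon$.*

*(c) For each $c$, $\sqrt{W_1(h_c)}\le\varphi(t)+t(\mu_c-\frac1k)+\varepsilon$.*

*(d) For each $c$, $\frac{W_1(h_c)}{\mu_c+\varepsilon}\le\kappa+t^2(\mu_c-\frac1k)+\varepsilon$. Moreover $\sum_c\frac{W_1(h_c)}{\mu_c+\varepsilon}\le\Theta+\varepsilon$.*

*Proof.* Apply (B) to each $h_c$. The resulting polynomials $Q_c$ sum to 1 identically, so the distance from $Q=(Q_c)_c$ to $\Delta_k$ is at most $2\sum_c\max(-Q_c,0)$. Let $H(G)$ be the point of $\Delta_k$ nearest to $Q(G)$.

For small $\eta,\eta'$, the mean and any fixed number of the weights of $H_c$ are as close as we wish to those of $h_c$. The weights of $h$, and those of $H$, sum to at most 1. The coefficients in (a) and (b) decay geometrically. It therefore suffices to prove the inequalities for a Gaussian function $H:\mathbb R^n\to\Delta_k$, without the final $+\varepsilon$.

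Let $H^{\rm odd}(G)=(H(G)-H(-G))/2$. This is the sum of the odd-degree parts of $H$.

(a) Put $v_1=e_1-e_2$, $v_2=e_2-e_3$ and $v_3=e_3-e_1$. We have $2v_1=v_1-v_2-v_3$, and similarly for $v_2,v_3$. So there are numbers $s_m(i,j)=-s_m(j,i)\in\{-1,0,1\}$ with
$$\tfrac12(e_i-e_j)=\tfrac14\sum_ms_m(i,j)v_m .$$
The functions $s_m(G)=\sum_{i,j}H_i(G)H_j(-G)s_m(i,j)$ are odd and take values in $[-1,1]$, and $H^{\rm odd}=\frac14\sum_ms_mv_m$. Since $|\sum_mb_mv_m|^2\le3\sum_mb_m^2$ for real $b_m$, (C) gives
$$\sum_{d\text{ odd}}\rho^dW_d(H)\le\frac3{16}\sum_{m=1}^3\sum_d\rho^dW_d(s_m)\le\frac9{8\pi}\arcsin\rho .$$

(b) We have $\|H^{\rm odd}\|^2\le\frac12$, and $2^{d-1}r^d\le4r^3$ for $d\ge3$.

(c) There is a unit-variance linear form $G_c$ with $\sqrt{W_1(H_c)}=\mathbb E[H_cG_c]$. This is at most
$$t\mu_c+\mathbb E(G_c-t)_+=t\mu_c+\varphi(t)-t/k.$$

(d) By Cauchy–Schwarz, $W_1(H_c)\le\mu_c\,\mathbb E[H_c(G_c)_+^2]$. The first claim follows from
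$$\mathbb E[H_c(G_c)_+^2]\le t^2\mu_c+\mathbb E\big((G_c)_+^2-t^2\big)_+=t^2\mu_c+\kappa-t^2/k .$$
For the second, note that $\sum_c\mathbb E[H_c(G_c)_+^2]\le\mathbb E(\max_cG_c)_+^2$. Let $X_c=\sqrt{1-1/k}\,G_c+Z_0/\sqrt k$, where $Z_0$ is an independent standard normal. Jensen's inequality in $Z_0$, followed by (D), gives
$$(1-1/k)\,\mathbb E(\max_c G_c)_+^2\le\mathbb E(\max_c X_c)_+^2\le\mathbb E(Z^*)^2.\qquad∎$$

## 3. The reduction

Fix $k$ and a small $\varepsilon>0$. Constants in $O(\varepsilon)$ depend only on $k$. Take $\tau$ from Lemma 1. The remaining constants are chosen in this order: a noise rate $\theta$, a degree $D$, a smoothness $T$, and the soundness $\delta$.

### 3.1 Smooth games

For an edge $e$, let $\sigma_e$ be the permutation matrix that swaps the two labels in each fibre of $\pi_e$. For a left vertex $u$, put $P_u=\mathbb E_{e\mid u}\sigma_e$. Call the game *$T$-smooth* if all entries of all the $P_u$ are at most $1/T$. The next construction is Khot's smoothing technique [K].

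**Lemma 2.** *For every $T$ and $\delta$, statement (A) holds for $T$-smooth games.*

*Proof.* Choose $i\in[T]$ uniformly and an edge $e=(u_i,v)$ of the original game. For $j\ne i$, choose $u_j$ independently from the left marginal. Join $(u_1,\dots,u_T)$ to $(i,(u_j)_{j\ne i},v)$. Labels are tuples, and the projection applies $\pi_e$ in coordinate $i$ and the identity elsewhere.

This game is 2-to-1, and it is satisfiable if the original is. Fixing $i$ and $(u_j)_{j\neq i}$ turns any labelling into a labelling of the original game, so the value does not increase.

Given the left vertex, $i$ is uniform. Two distinct labels can be merged only if they differ exactly in coordinate $i$, which has probability at most $1/T$. ∎

From now on the game is $T$-smooth. Put $P_v=0$ for right vertices $v$. For every vertex $w$, the matrix $P_w$ is then symmetric, has operator norm at most 1, and has rows of squared length at most $1/T$.

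### 3.2 Three basic tests

Let $L_w$ be the label set of $w$. Our graph has vertices $(w,x)$ with $x\in[k]^{L_w}$. A *test* is a distribution on pairs $\{(w,x),(w',x')\}$.

In each basic test, the coordinates of $x$ and $x'$ are divided into *blocks*. The blocks are sampled independently from a fixed distribution $\Lambda$.

- **Inner test** ($k=3$). Let $w=w'$ be a random endpoint of a random edge. There is one block $(x_a;x'_a)$ for each label $a$. It is a uniform pair of distinct colours.

- **Cross test** ($k=3$). Let $(w,w')=(u,v)$ be a random edge $e$. Block $j\in R$ is $(x|_{\pi_e^{-1}(j)};x'_j)$. Its first part is uniform in $[3]^2$. Then $x'_j$ is uniform among the colours not in that pair.

- **Two-step test** ($k\ge4$; compare [DMR, GS]). Choose $v$ from the right marginal, and two conditionally independent edges $e=(w,v)$ and $e'=(w',v)$. Block $j\in R$ is $(x|_{\pi_e^{-1}(j)};x'|_{\pi_{e'}^{-1}(j)})$. The patterns "both pairs constant", "only the first constant" and "only the second constant" each have probability $1/(2k)$. Otherwise neither pair is constant. Given the pattern, the pairs are uniform subject to having no colour in common.

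Each $\Lambda$ has three properties.

1. Both marginals are uniform.
2. One coordinate from each side forms a uniform pair of *distinct* colours, by colour symmetry. Hence $\mathbb E[\chi_s(x_a)\chi_{s'}(x'_{a'})]=-r\,\mathbf 1_{s=s'}$ for $a,a'$ in the same block.
3. The bipartite support graph of $\Lambda$ is connected. Indeed, every tuple is adjacent to a constant tuple, and the constant tuples form $K_{k,k}$ minus a perfect matching.

### 3.3 Repairing a noisy test

The *maximal correlation* of a distribution on $X\times Y$ is the norm of its conditional expectation operator on mean-zero functions. It is less than 1 when the support graph is connected.

**Lemma 3.** *Let $\Lambda$ be a distribution on a finite set $X\times Y$ with connected support graph. There are $\eta_0,C_0>0$ with the following property. Each distribution $\Lambda'$ with $\|\Lambda'-\Lambda\|_1\le\eta_0$ has a repair $\Lambda''$: a distribution that depends affinely on $\Lambda'$, has the marginals of $\Lambda'$, and has the support of $\Lambda$.*

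*Moreover, if $\|\Lambda'_j-\Lambda\|_1\le\eta\le\eta_0$ for $j=1,\dots,n$, then for all $F:X^n\to\Delta_k$ and $F':Y^n\to\Delta_k$,*
$$\Big|\mathbb E_{\otimes_j\Lambda'_j}\langle F(x),F'(x')\rangle-\mathbb E_{\otimes_j\Lambda''_j}\langle F(x),F'(x')\rangle\Big|\le C_0\eta .$$
*The constant $C_0$ does not depend on $n$.*

*Proof.* Let $\mathcal M$ send a signed measure to its pair of marginals. Every pair of signed measures on $X$ and $Y$ with equal total mass is the image of a signed measure on the support of $\Lambda$. To see this, take a spanning tree of the support graph and remove leaves one at a time.

Fix a linear right inverse $\mathcal R$ of this kind, and put
$$\Lambda''=\Lambda+\mathcal R\mathcal M(\Lambda'-\Lambda).$$
Then $\|\Lambda''-\Lambda\|_1=O(\eta)$. So for small $\eta_0$, $\Lambda''$ is a distribution with the stated marginals and support.

Let $K'_j$ and $K''_j$ be the conditional expectation operators of $\Lambda'_j$ and $\Lambda''_j$. The marginals agree, so these operators act between the same two $L^2$ spaces. Both fix constants and preserve mean zero. By continuity, for small $\eta_0$ both have norm at most some fixed $\rho_0<1$ on mean-zero functions. Also $\|K'_j-K''_j\|=O(\eta)$.

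The operators $\otimes_jK'_j$ and $\otimes_jK''_j$ both respect the orthogonal Efron–Stein decompositions of the two product spaces. On a component with $m$ coordinates, telescoping bounds the norm of their difference by $m\rho_0^{m-1}O(\eta)$. This is $O(\eta)$ uniformly in $m$. Finally, $F$ and $F'$ have norm at most 1. ∎

We use one value $\rho_0<1$ for all the basic tests with the given $k$.

### 3.4 The actual tests

Fix $\theta\in(0,\varepsilon]$ with $8\theta\le\eta_0$ for each basic test, and put $B=2/\theta$.

A *background* for $w$ is the random array
$$z=\operatorname{clip}\big(T^{1/4}P_wg\big).$$
Here $g\in\mathbb R^{L_w\times[k-1]}$ is standard Gaussian, and clip truncates each entry to $[-\frac1{2k},\frac1{2k}]$. The background defines a distribution on colours for each label $a$:
$$\nu_a(c)=\frac1k\Big(1+\sum_sz_{a,s}\chi_s(c)\Big)\ge\frac1{2k}.$$
The *$z$-noise* independently replaces each $x_a$, with probability $\theta$, by a sample from $\nu_a$.

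The *actual* version of a basic test proceeds as follows.

1. Choose $w,w'$ and the blocks as before.
2. Choose independent backgrounds $z$ for $w$ and $z'$ for $w'$, even if $w=w'$.
3. Let $\Lambda'_j$ be the law of block $j$ after $z$-noise is applied to $x$ and $z'$-noise to $x'$. A block has at most four coordinates, so $\|\Lambda'_j-\Lambda\|_1\le8\theta$.
4. Sample the blocks independently from the repairs $\Lambda''_j$.

The edge weights of our graph are the probabilities under the following test:

- for $k=3$, the actual inner test with probability $6/11$ and the actual cross test with probability $5/11$;
- for $k\ge4$, the actual two-step test.

**Completeness.** If $\ell$ satisfies the game, colour $(w,x)$ by $x_{\ell(w)}$. The labels $\ell(w)$ and $\ell(w')$ always lie in the same block, and $\Lambda''_j$ has the support of $\Lambda$. So every edge is cut.

**Computability.** Given the chosen game edges, the law of $(x,x')$ lives on a set of constant size. It depends on the projections, for which there are finitely many options. It depends continuously on $(P_w,P_{w'})$, which ranges over a compact set. A fixed finite table therefore supplies rational approximations within total variation $\varepsilon$, supported on the same legal pairs. This makes the reduction deterministic and polynomial-time, preserves completeness, and changes cut values by at most $\varepsilon$.

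If the graph has a self-loop, then the game is unsatisfiable, and we output a large fixed clique instead. Weights can be removed in the standard way, preserving colourability; see [GS, Remark 2.6].

## 4. Soundness: the common part

Fix a $k$-colouring of the graph. Let $F_w(x)=e_c$ when $(w,x)$ has colour $c$. Let $f_w(x)\in\Delta_k$ be the expectation of $F_w$ at a $z$-noisy copy of $x$, averaged also over the background $z$. As polynomials,
$$f_w(\xi)=\mathbb E_g\,F_w\big((1-\theta)\xi+\theta z\big).$$
By Lemma 3 and the independence of $z$ and $z'$, each actual test satisfies
$$\Pr[\text{edge is monochromatic}]=\mathbb E_{\rm basic}\langle f_w(x),f_{w'}(x')\rangle\pm O(\varepsilon).\tag{1}$$

**Lemma 4.** *For every $w$, $\|\nabla f_w\|^2\le B$ and $\|P_w\nabla f_w\|\le T^{-1/4}(1/\theta+2k\sqrt B)$.*

*Proof.* Drop the index $w$ and fix $x$. Put $\zeta_{a,s}=(1-\theta)\chi_s(x_a)+\theta z_{a,s}$. Then $F(\zeta)$ is the mean of $F$ under the product measure $p$ with marginals $p_a=(1-\theta)\mathbf 1_{x_a}+\theta\nu_a$. Every atom of $p_a$ has mass at least $\theta/(2k)$.

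For $y\sim p$, let $m_a(c)=\mathbb E[F(y)\mid y_a=c]-\mathbb EF(y)$. Since $F$ is affine in the variables of each coordinate, $\partial_{a,s}F(\zeta)=\frac1k\sum_c\chi_s(c)m_a(c)$. Hence
$$|\nabla F(\zeta)|^2\le\sum_a\frac1k\sum_c|m_a(c)|^2\le\frac2\theta\sum_a\mathbb E|m_a(y_a)|^2\le B.$$
The last step is Bessel's inequality in $L^2(p)$. As $\nabla f(x)=(1-\theta)\,\mathbb E_g\nabla F(\zeta)$, the first claim follows.

Let $K$ be the random diagonal 0/1 matrix that marks the unclipped entries of $z$. The map $g\mapsto F(\zeta)$ is Lipschitz and has Euclidean norm at most 1. Its gradient is $\theta T^{1/4}PK\nabla F(\zeta)$ almost everywhere. Gaussian integration by parts and Bessel's inequality give
$$\theta T^{1/4}\,\big|P\,\mathbb E_g[K\nabla F(\zeta)]\big|=\big|\mathbb E_g[g\otimes F(\zeta)]\big|\le1 .$$

Each entry of $T^{1/4}Pg$ has variance at most $T^{-1/2}$, so it is clipped with probability at most $4k^2T^{-1/2}$. Applying Cauchy–Schwarz to each entry gives
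$$\big|\mathbb E_g[(I-K)\nabla F(\zeta)]\big|^2\le4k^2T^{-1/2}B.$$
Since $\|P\|\le1$, the last two bounds give the second claim at every $x$. ∎

Let $J_w=\{a:\operatorname{Inf}_a(f_w)>\tau\}$, so that $|J_w|\le B/\tau$. Let $h_w$ be $f_w$ averaged over the coordinates in $J_w$:
$$h_w=\sum_{S\cap J_w=\emptyset}(f_w)_S .$$
It takes values in $\Delta_k$ and has all influences at most $\tau$.

The gradient $\nabla h_w$ arises from $\nabla f_w$ by averaging over the coordinates in $J_w$ and then deleting the entries with $a\in J_w$. The columns of $P_w$ indexed by $J_w$ form a matrix of norm at most $\sqrt{|J_w|/T}$. Therefore
$$\|P_w\nabla h_w\|\le T^{-1/4}(1/\theta+2k\sqrt B)+B/\sqrt{\tau T}.\tag{2}$$

Choose $D$ with $\rho_0^{D/2}\le\varepsilon$.

For a function $h$ on $[k]^L$ and an edge $e$, define $h^e$ on $[k]^R$ as follows. Delete every monomial that uses both labels of some fibre of $\pi_e$. Then replace each variable $\xi_{a,s}$ by $\xi_{\pi_e(a),s}$.

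The trivial bound is $W_d(h^e)\le2^dW_d(h)$. On average over $e$, the backgrounds save a factor of two.

**Lemma 5.** *If $T$ is large enough, then for every left vertex $u$ and $1\le d\le D$,*
$$\mathbb E_{e\mid u}W_d(h^e)\le2^{d-1}W_d(h)+\varepsilon^2 ,$$
*where $h$ is $h_u$ or any one of its $k$ components.*

*Proof.* A degree-$d$ coefficient of $h^e$ is a sum of $2^d$ coefficients of $h$. Choose one of its $d$ fibres, and group these terms into $2^{d-1}$ pairs that differ only in that fibre. Apply Cauchy–Schwarz to the sum of the pairs. Summing over all coefficients and all $d$ choices of fibre gives
$$d\,W_d(h^e)\le2^{d-1}\sum_{\text{fibres }\{a,a'\}}\sum_s\big\|(\partial_{a,s}+\partial_{a',s})h^{=d}\big\|^2
=2^{d-1}\Big(d\,W_d(h)+\langle\nabla h^{=d},\sigma_e\nabla h^{=d}\rangle\Big).$$
The last inner product averages over $e$ to $\langle\nabla h^{=d},P_u\nabla h^{=d}\rangle$. This is at most $\sqrt B\,\|P_u\nabla h_u\|$, which tends to 0 as $T\to\infty$ by (2). ∎

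Fix such a $T$, large enough that also $D/\sqrt T\le\varepsilon$. Finally choose $\delta$ with $B^3\delta/\tau\le\varepsilon^2$.

**Proposition 6.** *Suppose the game has value at most $\delta$. Up to $O(\varepsilon)$, the probability of a monochromatic edge in each actual test is as follows:*

$$\text{inner:}\qquad \mathbb E_w\sum_{d\ge0}(-r)^dW_d(f_w);\tag{3}$$
$$\text{cross:}\qquad \mathbb E_{e=(u,v)}\sum_{d=0}^D(-r)^d\big\langle(h_u^e)^{=d},h_v^{=d}\big\rangle;\tag{4}$$
$$\text{two-step:}\qquad \mathbb E_v\sum_{d=0}^D(-r)^d\big\|\mathbb E_{e=(u,v)\mid v}(h_u^e)^{=d}\big\|^2.\tag{5}$$

*Proof.* We evaluate the right side of (1). Formula (3) follows at once from property 2 of $\Lambda$. The other two tests need two steps.

*Step 1: replacing $f$ by $h$.* Let $I_j$ and $I'_j$ be the total influence of the labels of block $j$ on $f_w$ and on $f_{w'}$. We claim that
$$\mathbb E\sum_jI_jI'_j\le B^2\delta.\tag{6}$$

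Let each vertex $w$ choose label $a$ with probability at least $\operatorname{Inf}_a(f_w)/B$, which is possible by Lemma 4. For the cross test, this random labelling has expected value at least $B^{-2}\,\mathbb E\sum_jI_jI'_j$. For the two-step test, let each right vertex $v$ instead choose a random edge $e'=(w',v)$, draw a fresh label for $w'$, and project it by $\pi_{e'}$. The same lower bound holds. This proves (6).

Now fix the chosen edges, and group the monomials of each function by the set of blocks they use. Groups with different sets of blocks are uncorrelated under the basic test.

Let $J^*$ be the set of blocks that meet $J_w$ or $J_{w'}$, so $|J^*|\le2B/\tau$. The groups that avoid $J^*$ are the same for $f$ and $h$. For either pair of functions, the groups that use block $j$ contribute at most $\sqrt{I_jI'_j}$ in total absolute value, by Cauchy–Schwarz. Replacing $f_w,f_{w'}$ by $h_w,h_{w'}$ therefore changes (1) by at most
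$$2\,\mathbb E\sum_{j\in J^*}\sqrt{I_jI'_j}\le2\sqrt{(2B/\tau)\,B^2\delta}=O(\varepsilon).$$

*Step 2: expanding.* A monomial of degree greater than $D$ uses more than $D/2$ blocks. Deleting these monomials from both functions costs at most $2\rho_0^{D/2}$.

By smoothness, a fixed monomial of degree at most $D$ uses both labels of some fibre with probability at most $D^2/T$. Deleting these monomials costs at most $2D/\sqrt T$ on average.

By property 2, two remaining monomials have correlation $(-r)^d$ if they project to the same monomial of degree $d$, and 0 otherwise. This gives (4). It also gives (5), because $e$ and $e'$ are independent given $v$. ∎

## 5. Proof of Theorem 1

Let $k=3$, and suppose the game has value at most $\delta$. Below, $w$ is a random endpoint of a random edge.

**Reduction to one function.** Let $b_w=\mathbb Ef_w-(\frac13,\frac13,\frac13)$. The degree-0 term of (3) is $\frac13+\mathbb E|b_w|^2$. The degree-0 term of (4) is
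$$\tfrac13+\mathbb E\langle b_u,b_v\rangle\ge\tfrac13-\mathbb E|b_w|^2.$$
With weights $6/11$ and $5/11$, these terms contribute at least $\frac13$.

For $d\ge1$, the arithmetic–geometric mean inequality gives
$$2^{-d}\big|\langle(h_u^e)^{=d},h_v^{=d}\rangle\big|\le2^{-(d+1)/2}\cdot\tfrac12\Big(2^{1-d}W_d(h_u^e)+W_d(h_v)\Big).$$
By Lemma 5, for $d\le D$ the average of the right side is at most $2^{-(d+1)/2}(\mathbb E_wW_d(h_w)+\varepsilon^2)$. So the cut fraction is at most
$$\frac23+\mathbb E_w\sum_{S\neq\emptyset}c_w(S)\,\|(f_w)_S\|^2+O(\varepsilon),\tag{7}$$
where, with $d=|S|$,
$$c_w(S)=\frac5{11}\,2^{-(d+1)/2}\,\mathbf 1_{S\cap J_w=\emptyset}-\frac6{11}\Big(-\frac12\Big)^d .$$

Fix $w$ and drop it from the notation. We bound the sum in (7).

**The influential coordinates.** Lemma 1 does not apply to $f$, because of the coordinates in $J$. Replace each of them by the plurality of $N$ fresh uniform variables, averaging over uniform tie-breaking. Call the resulting $\Delta_3$-valued function $\tilde f$.

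The influences of the coordinates outside $J$ do not increase. The influences of the new variables tend to 0 as $N\to\infty$. So Lemma 1 applies to $\tilde f$ for large $N$.

By colour symmetry, there is a number $\lambda_N$ such that, for every mean-zero $\psi$ on $[3]$, the degree-1 part of $\psi(\operatorname{Plur}(y))$ is $\lambda_NN^{-1/2}\sum_i\psi(y_i)$. Take $\psi(c)=e_c-(\frac13,\frac13,\frac13)$. The central limit theorem gives
$$\frac23\lambda_N=\frac{\mathbb E[\text{largest colour count}]-N/3}{\sqrt N}\longrightarrow\frac{M_3}{\sqrt3}=\frac{\sqrt3}{2\sqrt\pi}.$$
So $\lambda_N^2\to27/(16\pi)>0.537$. Put $\gamma=0.537$.

Under the substitution, $f_S$ yields a degree-$|S|$ part of squared norm $\lambda_N^{2|S\cap J|}\|f_S\|^2$. Different sets $S$ yield disjoint sets of monomials. Hence, for large $N$,
$$W_d(\tilde f)\ge\sum_{|S|=d}\gamma^{|S\cap J|}\|f_S\|^2.$$
Lemma 1(a), divided by $\sqrt{0.3}$, now gives
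$$\sum_{|S|\text{ odd}}0.3^{(|S|-1)/2}\gamma^{|S\cap J|}\|f_S\|^2\le\frac9{8\pi}\cdot\frac{\arcsin\sqrt{0.3}}{\sqrt{0.3}}+2\varepsilon\le0.379+2\varepsilon.\tag{8}$$
Here we used $9/(8\pi)<0.3581$ and $\arcsin(\sqrt{0.3})/\sqrt{0.3}<1.0583$.

**Comparing coefficients.** For every nonempty $S$, with $d=|S|$,
$$c(S)\le\frac1{21}+\frac{19}{42}\,\mathbf 1_{d\text{ odd}}\;0.3^{(d-1)/2}\,\gamma^{|S\cap J|}.\tag{9}$$
The following table checks every case.

| case | left side | right side |
|---|---|---|
| $d=1$, $S\cap J=\emptyset$ | $1/2$ | $1/2$ |
| $d=1$, $S\subseteq J$ | $3/11<0.273$ | $>0.290$ |
| $d=3$, $S\cap J=\emptyset$ | $2/11<0.182$ | $11/60>0.183$ |
| $d=3$, $S\cap J\ne\emptyset$ | $3/44<0.0682$ | $>0.0686$ |
| $d=5$, $S\cap J=\emptyset$ | $13/176<0.074$ | $>0.088$ |
| $d=5$, $S\cap J\ne\emptyset$ | $3/176<0.018$ | $>1/21$ |
| $d=2$ | $<0.025$ | $1/21>0.0476$ |
| $d=4$ | $<0.0463$ | $1/21$ |
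| $d\ge6$ | $<0.041$ | $\ge1/21$ |

Since $f$ takes values in $\Delta_3$, we have $\sum_{S\ne\emptyset}\|f_S\|^2\le\frac23$. By (8) and (9),
$$\sum_{S\neq\emptyset}c(S)\|f_S\|^2\le\frac2{63}+\frac{19}{42}\cdot0.379+\varepsilon<0.2032+\varepsilon .$$
By (7), every colouring cuts at most $0.8699+O(\varepsilon)$ of the weight. This is below $0.87$ for small $\varepsilon$. Together with completeness and Lemma 2, this proves Theorem 1. ∎

## 6. Proofs of Theorems 2 and 3

Let $k\ge4$, and suppose the game has value at most $\delta$. Mills' inequality gives $t/k\le\varphi(t)$. Hence $t^2/k\le t\varphi(t)\le\varphi(1)<\frac14$, and so
$$0<qt^2\le rt^2<\tfrac13 .$$

Put
$$\mu_{u,c}=\mathbb Eh_{u,c},\qquad b_{v,c}=\mathbb E_{e=(u,v)\mid v}\,\mu_{u,c}-\tfrac1k ,$$
so that $\sum_cb_{v,c}=0$. Let $X_{e,c}$ be the degree-1 part of $h^e_{u,c}$, and put
$$Y=\sum_c\mathbb E_v\big\|\mathbb E_{e\mid v}X_{e,c}\big\|^2 .$$
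The trivial bound and Lemma 5 give
$$\|X_{e,c}\|^2\le2W_1(h_{u,c}),\qquad\mathbb E_{e\mid u}\|X_{e,c}\|^2\le W_1(h_{u,c})+\varepsilon^2.\tag{10}$$
In particular, $Y\le\mathbb E_uW_1(h_u)+O(\varepsilon)$.

The terms of (5) are bounded as follows.

- The term $d=0$ is $\frac1k+\mathbb E_v\sum_cb_{v,c}^2$.
- The term $d=1$ is $-rY$.
- The other even terms are nonnegative.
- By Jensen's inequality, Lemma 5 and Lemma 1(b), the other odd terms sum to at least $-4r^3(\frac12-\mathbb E_uW_1(h_u))-O(\varepsilon)$. This is at least $-4r^3(\frac12-Y)-O(\varepsilon)$.

So the cut fraction is at most
$$1-\frac1k+2r^3+qY-\mathbb E_v\sum_cb_{v,c}^2+O(\varepsilon).\tag{11}$$
We bound $Y$ by Cauchy–Schwarz, with two different choices of weights.

### Proof of Theorem 2

Put
$$\ell_{u,c}=\varphi(t)+t(\mu_{u,c}-\tfrac1k)+\varepsilon\ \ge\ \varepsilon .$$
Its conditional mean given $v$ is $\ell_{v,c}=\varphi(t)+tb_{v,c}+\varepsilon$. Define
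$$A_{v,c}=\mathbb E_{e\mid v}\frac{\|X_{e,c}\|^2}{\ell_{u,c}} .$$
Cauchy–Schwarz gives $Y\le\sum_c\mathbb E_v[\ell_{v,c}A_{v,c}]$.

Lemma 1(c) says that $W_1(h_{u,c})\le\ell_{u,c}^2$. Together with (10), this yields
$$0\le A_{v,c}\le2\ell_{v,c},\qquad\mathbb E_v[A_{v,c}-\ell_{v,c}]\le\varepsilon .$$
Dropping the indices $v,c$, write
$$\ell A=\ell^2+(\varphi(t)+\varepsilon)(A-\ell)+tb\,(A-\ell).$$
The middle term has mean at most $O(\varepsilon)$. The last term is at most $t|b|\ell$. Summing over $c$ and using $\sum_cb_{v,c}=0$, we get
$$Y\le k\varphi(t)^2+\mathbb E_v\sum_c\Big(2t^2b_{v,c}^2+t\varphi(t)|b_{v,c}|\Big)+O(\varepsilon).$$

For every real $b$,
$$qt\varphi(t)|b|-(1-2qt^2)b^2\le\frac{q^2t^2\varphi(t)^2}{4-8qt^2}.$$
So (11) is at most $s_k+O(\varepsilon)$. Together with completeness and Lemma 2, this proves the theorem. ∎

### Proof of Theorem 3

*Hardness.* This time put
$$A_{v,c}=\mathbb E_{e\mid v}\frac{\|X_{e,c}\|^2}{\mu_{u,c}+\varepsilon}.$$
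By (10) and Lemma 1(d),
$$0\le A_{v,c}\le2(\kappa+t^2b_{v,c}+\varepsilon),\qquad\sum_c\mathbb E_vA_{v,c}\le\Theta+O(\varepsilon).$$
Cauchy–Schwarz gives
$$Y\le\sum_c\mathbb E_v\Big[\Big(\frac1k+b_{v,c}+\varepsilon\Big)A_{v,c}\Big]\le\frac\Theta k+\mathbb E_v\sum_c\Big(2t^2b_{v,c}^2+2\kappa|b_{v,c}|\Big)+O(\varepsilon).$$

Insert this in (11). Use $qY\le rY$, and note that for every real $b$,
$$2r\kappa|b|-(1-2rt^2)b^2\le3r^2\kappa^2 .$$
The cut fraction is then at most
$$1-\frac1k+\frac{r\Theta}k+2r^3+3kr^2\kappa^2+O(\varepsilon).$$
Now $r\Theta/k=r^2(M_k^2+\operatorname{Var}Z^*)$ and $\kappa=O(\ln k/k)$. Taking $\varepsilon$ small in terms of $k$, the bound is $\beta_k+O(1/(k^2\ln k))$, with an absolute constant.

*The algorithm.* We follow the analysis of [FJ]. Let $w_d$ be the Hermite weights of the map $G\mapsto e_{\arg\max_cG_c}$ on $\mathbb R^k$. An edge whose vectors have inner product $\rho\in[-r,1]$ contributes $(1-\frac1k)(1-\rho)$ to the relaxation. The rounding cuts it with probability $1-\sum_dw_d\rho^d$.

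We have $w_0=1/k$ and $\sum_dw_d=1$. By symmetry, the first Gaussian moment of cell $c$ has coordinate $c$ equal to $M_k/k$ and every other coordinate equal to $-rM_k/k$. Hence $w_1=rM_k^2$.

For the indicator of a set of measure $1/k$, Hölder's inequality and hypercontractivity bound the norm of the degree-2 part by $(p-1)k^{-1+1/p}$, for every $p\ge2$. Taking $p=2\ln k$ gives $w_2=O(\ln^2k/k)$.

For $\rho\ge0$, convexity shows that the cut probability is at least the edge's contribution to the relaxation. For $\rho=-y$ with $0\le y\le r$, their ratio is at least
$$\frac{1-\frac1k+w_1y}{(1-\frac1k)(1+y)}-2(w_2r^2+r^4).$$
The fraction is nonincreasing in $y$, because $w_1\le1-\frac1k$, and it equals $\beta_k$ at $y=r$. Hence $\alpha_k\ge\beta_k-O(\ln^2k/k^3)$. ∎
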